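# CM modular forms have abelian motives, and Chow–Heegner points are algebraic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Scholl's motive of a CM newform of any weight is isomorphic, in André's category, to the motive of its Hecke character. We also prove that the complex Chow–Heegner points of Bertolini, Darmon and Prasanna are algebraic and satisfy the expected reciprocity law, without assuming the Hodge or Tate conjecture. As a consequence of the first result, all Tate classes in tensor products of modular motives are spanned by motivated classes. The proofs use a holomorphic theta form on a Kuga variety over a Picard modular surface.

## 1. Introduction

A newform $f$ of weight $k$ with complex multiplication by an imaginary quadratic field $K$ has two motives. Scholl's motive $M(f)$ is cut out of a Kuga–Sato variety [Sl]. The motive $M(\psi)$ of the underlying Hecke character is built from CM elliptic curves. They have the same $L$-function, so they ought to be isomorphic.

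Okazaki and Yamauchi [OY] meet an instance of this in their study of $H^2$ of a Siegel threefold. Its transcendental part comes from the elliptic modular surface of level 4 and belongs to a CM form of weight 3. That surface happens to be the Fermat quartic, and they identify the motive by dominating it by a product of curves. They also realize the holomorphic 2-form of the threefold as a theta lift. We show that theta forms can replace the explicit geometry, for every field, weight and level.

### Previous results

- In weight 2 the isomorphism follows from a theorem of Shimura [Sh1].
- In higher weight, the Galois representations and the periods of the two motives have been compared separately; see [Sr, Ch. V], [BDP2] and [LVW]. To my knowledge, an isomorphism of motives was known only in special cases with explicit geometry, such as modular K3 surfaces and Schoen's threefold [Sn].
- Bertolini, Darmon and Prasanna [BDP2] observed that an algebraic cycle inducing the isomorphism would turn generalized Heegner cycles into algebraic points on CM elliptic curves. They defined $p$-adic and complex versions of these *Chow–Heegner points* unconditionally, and proved rationality results for the $p$-adic ones. In the complex case they gave numerical evidence, but were "unable to prove rationality (or even algebraicity)".

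The recently announced Hodge conjecture for CM abelian varieties [OAI] does not settle these questions, because the problem is to connect the Kuga–Sato variety with an abelian variety in the first place. We do not use it.

### New results

Fix $K\subset\overline{\mathbb Q}\subset\mathbb C$, with ring of integers $\mathcal O$. Let $A/\overline{\mathbb Q}$ be the elliptic curve $\mathbb C/\mathcal O$, with coordinate $t$. Put $r=k-2\ge1$ and $n=r+1$. A *motive* is an André motive with rational coefficients [An]. Varieties and motives are over $\overline{\mathbb Q}$ unless stated otherwise, and $G_F$ is the absolute Galois group of $F$.

For $m\ge1$, let $T_m=T_m(K)\subset\mathfrak h^1(A)^{\otimes m}$ be the summand on which the $m$ actions of $K$ agree. It is simple of rank two, has Hodge types $(m,0)$ and $(0,m)$, and has endomorphism field $K$.

**Theorem A.** *Let $f$ be a newform of weight $k$ with CM by $K$, Hecke character $\psi$ and coefficient field $L$. Over $\overline{\mathbb Q}$,*
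$$M(f)\cong T_n^{\oplus[L:\mathbb Q]}.$$
*Over $\mathbb Q$ we have $M(f)\otimes_LL_\psi\cong\operatorname{Res}_{K/\mathbb Q}M(\psi)$, where $L_\psi$ is the field of values of $\psi$. In particular, these are isomorphisms of motives for absolute Hodge cycles.*

Let $W$ be the smooth projective Kuga–Sato variety of dimension $n$ over $X_1(N)$, with $N\ge5$. Let $M_K\subset\mathfrak h^n(W)$ be the part of Scholl's cuspidal motive belonging to eigenforms with CM by $K$. The weight $-1$ Hodge structure
$$H=H_{2r+1}(W\times A^r)(-r)$$
has a Künneth quotient $H_K=\underline{\mathrm{Hom}}(M_K,H^r(A^r))$.

Call an $r$-dimensional cycle $\Delta$ on $W\times A^r$ a *Heegner-type cycle* if it is homologically trivial and supported on $Z\times A^r$, where $Z$ is a finite union of fibres $\mathcal E_y^r$ with $\mathcal E_y$ isogenous to $A$. All generalized Heegner cycles of [BDP1] are of this kind.

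**Theorem B.** *Let $\Phi:H\to H_1(A)$ be a morphism of Hodge structures that factors through $H_K$. For a Heegner-type cycle $\Delta$, put*
$$P(\Delta)=\Phi(\mathrm{AJ}_{\mathbb C}\Delta)\in A(\mathbb C)\otimes\mathbb Q,$$
*where $\mathrm{AJ}_{\mathbb C}$ is the complex Abel–Jacobi map. Then $\Phi$ is motivated, and:*

1. *$P(\Delta)\in A(\overline{\mathbb Q})\otimes\mathbb Q$.*
2. *For every prime $\ell$, the Kummer class of $P(\Delta)$ is the image under $\Phi$ of the $\ell$-adic Abel–Jacobi class of $\Delta$.*
3. *If $A$ and $\Phi$ are defined over a number field $F$, then $P(\sigma\Delta)=\sigma P(\Delta)$ for all $\sigma\in G_F$. In particular, $P(\Delta)\in A(F)\otimes\mathbb Q$ if $\Delta$ is defined over $F$.*

For generalized Heegner cycles, the $P(\Delta)$ are the complex Chow–Heegner points of [BDP2]. They are computed from the integrals $\int_{i\infty}^{\tau}(z-\bar\tau)^rf(z)\,dz$ with $\tau\in K$ [BDLP]. Theorem B thus solves the problem left open in [BDP2], with no hypothesis on class numbers, conductors or $L$-values.

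**Corollary C.** *In any tensor product of Tate twists of motives of newforms of weight $\ge2$, with or without CM, every Tate class is a $\mathbb Q_\ell$-linear combination of motivated classes.*

Combining the method with Weissauer's description of 2-forms gives the general form of the phenomenon in [OY].

**Corollary D.** *Let $S$ be a smooth projective model of a Siegel modular threefold of neat congruence level. Every simple summand of $\mathfrak h^2(S)$ is either $\mathbb Q(-1)$ or a summand of $M(f)$ for a CM newform $f$ of weight 3.*

I do not prove that the isomorphism in Theorem A is induced by an algebraic cycle. Theorem A reduces that statement to the Lefschetz standard conjecture. All four results above are unconditional.

### Method

Over a modular curve in a Picard modular surface, the universal abelian threefold is isogenous to $\mathcal E^2\times A$. Its $r$-th fibre power therefore receives maps both from the Kuga variety $\mathcal E^r$ and from (curve)$\,\times A^r$. We construct a holomorphic $n$-form that restricts to a prescribed weight $k$ theta series on the first, and to weight 2 theta series on the second. Restrictions of the second kind detect the form, which reduces Theorem A to weight 2.

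For Theorem B, we show that the Abel–Jacobi invariants, taken modulo algebraic points, glue to a homogeneous function invariant under an arithmetic group. Such a function must vanish.

Detecting holomorphic forms on translates of a Shimura subvariety is an idea of Oda [Od]. Our form is a theta lift from $U(1)$ to $U(2,1)$, of the kind studied in [GR]. We construct it directly.

## 2. Forms of type $K$

We use the following facts from [An]. Motives form a semisimple Tannakian category. Its morphisms include algebraic correspondences and are absolute Hodge. Morphisms over a number field $F$ are the $G_F$-invariant morphisms over $\overline{\mathbb Q}$.

Let $X$ be smooth and quasi-projective, and let $\overline X$ be a smooth projective compactification with simple normal crossing boundary. Define $\mathfrak h^n(X)$ to be the quotient of $\mathfrak h^n(\overline X)$ by the Gysin images of the boundary components. Its realization is the lowest weight part $W_nH^n(X)$ [De]. It is independent of $\overline X$ and contravariant in $X$, because morphisms extend to suitable compactifications and realization is faithful and exact.

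The $(n,0)$-part of $\mathfrak h^n(X)$ is $H^0(\overline X,\Omega^n)$. We call its elements *regular $n$-forms* on $X$. Let $\epsilon$ be the projector onto the $T_n$-isotypic summand. A regular form $\alpha$ is *of type $K$* if $\epsilon\alpha=\alpha$. Semisimplicity gives three facts.

- **(F1)** The projector $\epsilon$ commutes with every pullback.
- **(F2)** If $\pi$ is dominant and $\pi^*\alpha$ is of type $K$, then so is $\alpha$. Indeed, $\pi^*(\alpha-\epsilon\alpha)=0$.
- **(F3)** Put $\mathcal H(X)=\mathrm{Hom}(T_n,\mathfrak h^n(X))$, a $K$-vector space. Evaluation on $dt^{\otimes n}$ identifies $\mathcal H(X)\otimes_K\mathbb C$ with the space of forms of type $K$.

Write $e(x)=\exp(2\pi ix)$. For a finite-dimensional $\mathbb Q$-vector space $P$, let $\mathcal S(P)$ be the space of complex functions supported on a lattice and periodic under a lattice. For $\phi\in\mathcal S(K)$ and $m\ge1$, Hecke's series
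$$\theta_{m,\phi}(\tau)=\sum_{x\in K}\phi(x)\,x^m\,e(x\bar x\tau)$$
is a cusp form of weight $m+1$. We use two classical facts.

- **(T1)** The functions $\theta_{m,\phi}(a\tau)$, with $a\in\mathbb Q_{>0}$, span the same space as the functions $f(a\tau)$, with $f$ a newform of weight $m+1$ with CM by $K$.
- **(T2)** The abelian variety of a weight 2 newform with CM by $K$ is isogenous to a power of $A$ [Sh1].

So, on a suitable modular curve $C$, the form $\theta_{1,\phi}\,d\tau$ is a linear combination of pullbacks of $dt$ along maps $C\to A$. It follows that
$$\theta_{1,\phi}(\tau)\,d\tau\wedge dt_1\wedge\dots\wedge dt_r\quad\text{is of type }K\text{ on }C\times A^r.\tag{1}$$

## 3. A theta form over a Picard modular surface

### 3.1. The variety

Fix $\delta=i\eta\in K$ with $\eta>0$. Let $V=K^3$, with standard basis $\mathbf e_1,\mathbf e_2,\mathbf e_3$. Put $\Lambda=\mathcal O^3$ and $V_{\mathbb R}=\mathbb C^3$. Define
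$$s(a,b)=a_3\bar b_1-a_1\bar b_3-\frac{a_2\bar b_2}{2\delta}.$$
Then $h=s/\delta$ is Hermitian of signature $(2,1)$. Let $G=SU(V,h)$. The stabilizer of $\mathbf e_2$ in $G$ is $SL_2$, acting on the first and third coordinates.

The negative lines in $V_{\mathbb R}$ form the ball
$$D=\{z=(\tau,w,1):\ \operatorname{Im}\tau>|w|^2/4\eta\}.$$
For $\gamma\in G(\mathbb R)$, write $\gamma z=\nu(\gamma,z)\,\gamma\langle z\rangle$ with $\gamma\langle z\rangle\in D$.

For $z\in D$ and $v\in V_{\mathbb R}$, put
$$u_1=v_1-\tau v_3,\qquad u_2=v_2-wv_3,\qquad u_3=s(z,v).$$
These coordinates define a complex structure $J_z$ on $V_{\mathbb R}$, equal to $i$ on $z^\perp$ and to $-i$ on $\mathbb Cz$. The pair $u=(u_1,u_2)$ gives coordinates on $V_{\mathbb R}/\mathbb Cz\cong z^\perp=\{u_3=0\}$.

Let $\Gamma$ have finite index in a neat congruence subgroup of $G(\mathbb Q)$ preserving $\Lambda$. The tori $\mathcal A_z=(V_{\mathbb R},J_z)/\Lambda$ form the usual PEL abelian scheme $\mathcal A\to\Gamma\backslash D$. Let
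$$X=(\Lambda^r\rtimes\Gamma)\backslash(D\times V_{\mathbb R}^r)$$
be its $r$-th fibre power. It is defined over $\overline{\mathbb Q}$. A superscript $(j)$ denotes coordinates on the $j$-th factor, and $[a]_j$ denotes multiplication by $a\in\mathcal O$ on that factor.

### 3.2. The theta function

Let $P=K\oplus\mathbb Q$ and $\phi\in\mathcal S(P)$. Define
$$g_{\phi,x}(t)=\sum_{m\in\mathbb Q}\phi(x,m)\,e\Big(\frac{\delta m^2}{2}+mt+\frac{t^2}{4\delta}\Big),$$
$$\Theta_\phi(z;u)=\sum_{x\in K}e(x\bar x\tau+xu_1)\,g_{\phi,x}(u_2+\bar xw).$$

**Lemma 1.** *The function $\Theta_\phi$ is holomorphic on $D\times\mathbb C^2$. For each $\gamma\in G(\mathbb Q)$ there is $\phi'\in\mathcal S(P)$ such that*
$$\Theta_\phi(\gamma\langle z\rangle;\gamma u)=\nu(\gamma,z)\,\Theta_{\phi'}(z;u).$$
*For $\gamma$ in a sufficiently small $\Gamma$, one can take $\phi'=\phi$.*

*Proof.* Let $\mathsf Z$ be a complex symmetric bilinear form on $P$ with $\mathsf Y=\operatorname{Im}\mathsf Z>0$, and let $\xi\in\mathrm{Hom}_{\mathbb Q}(P,\mathbb C)$. Writing $\mathsf Z[p]=\mathsf Z(p,p)$, put
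$$\vartheta_\phi(\mathsf Z,\xi)=\exp\big(\tfrac\pi2\mathsf Y^{-1}[\xi]\big)\sum_{p\in P}\phi(p)\,e\big(\tfrac12\mathsf Z[p]+\xi(p)\big).$$
The classical transformation formula (see [Sh2, §1]) says the following. For $\gamma\in Sp(P\oplus P^*)$ with lower blocks $\mathsf C,\mathsf D$, there is $\phi'$ such that
$$\vartheta_\phi\big(\gamma\mathsf Z,{}^t(\mathsf C\mathsf Z+\mathsf D)^{-1}\xi\big)=\det(\mathsf C\mathsf Z+\mathsf D)^{1/2}\,\vartheta_{\phi'}(\mathsf Z,\xi).\tag{2}$$
On a congruence subgroup depending on $\phi$, we have $\phi'=\pm\phi$.

For $z\in D$, define $\mathsf Z$ by
$$\tfrac12\mathsf Z[(x,m)]=\tau x\bar x+\frac\delta2m^2+wm\bar x+\frac{w^2}{4\delta}\bar x^2.$$
In terms of the real coordinate $\tilde m=m+(w\bar x-\bar wx)/2\delta$, we have
$$\mathsf Y[(x,m)]=2\big(\operatorname{Im}\tau-|w|^2/4\eta\big)|x|^2+\eta\,\tilde m^2,\tag{3}$$
which is positive definite.

Identify $P\oplus P^*$ with $V$ as follows. If $p=(x,m)$ and $p^*(x',m')=\mathrm{Tr}(yx')+lm'$, send $(p,p^*)$ to $v=(y,\ l+\delta m,\ -\bar x)$. The standard symplectic form becomes $\pm\mathrm{Tr}_{K/\mathbb Q}\,s$. Direct substitution shows that $\xi=\mathsf Zp+p^*$ is the linear form
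$$\xi(x',m')=u_1x'+u_2m'+\Big(u_3+\frac{wu_2}{2\delta}\Big)\bar x'.\tag{4}$$
Thus $\mathsf Z$ is the period matrix of $J_z$, and $z\mapsto\mathsf Z$ is equivariant for $G\subset Sp(P\oplus P^*)$.

When $u_3=0$, formula (4) becomes
$$\xi(x,m)=\Big(u_1+\frac{\bar wu_2}{2\delta}\Big)x+u_2\tilde m.$$
The linear form $x$ is isotropic for the dual of $|x|^2$, so (3) gives $\mathsf Y^{-1}[\xi]=u_2^2/\eta$. The exponential prefactor is therefore $e(u_2^2/4\delta)$. Comparing exponents now gives $\Theta_\phi=\vartheta_\phi|_{u_3=0}$. This proves convergence and holomorphy.

An element $\gamma\in G(\mathbb Q)$ acts on $(u_1,u_2)$ with determinant $\nu^{-1}$, because $\det\gamma=1$. It multiplies $u_3$ by $\nu^{-1}$. The coordinate change (4) is unimodular, so $\det(\mathsf C\mathsf Z+\mathsf D)=\nu^2$. Now apply (2). On a congruence subgroup the remaining sign is a character, unless $\Theta_\phi=0$, and we pass to its kernel. ∎

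### 3.3. The differential form

With $(z_1,z_2)=(\tau,w)$, define the holomorphic $n$-form
$$\Omega_\phi=\sum_{i_0,\dots,i_r\in\{1,2\}}\frac{\partial^n\Theta_\phi}{\partial u_{i_0}\cdots\partial u_{i_r}}(z;0)\ dz_{i_0}\wedge du^{(1)}_{i_1}\wedge\dots\wedge du^{(r)}_{i_r}.$$
Consider the following conditions on an $n$-form $\alpha$ on $X$, where $\sigma$ permutes the factors:
$$[a]_j^*\alpha=a\alpha\quad(a\in\mathcal O,\ 1\le j\le r),\qquad\sigma^*\alpha=\operatorname{sgn}(\sigma)\,\alpha.\tag{5}$$

**Proposition 2.** *In the notation of Lemma 1, $\gamma^*\Omega_\phi=\Omega_{\phi'}$. For sufficiently small $\Gamma$, the form $\Omega_\phi$ descends to a regular form on $X$ satisfying (5).*

*Proof.* Let $\Theta^{(n)}_\phi(z;\cdot)$ be the $n$-th derivative at $u=0$. It is a symmetric multilinear form on $V_{\mathbb R}/\mathbb Cz$. We have $du\equiv dv-v_3\,dz$ modulo $z$. Terms containing $dz$ twice vanish by symmetry, so
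$$\Omega_\phi=\Theta_\phi^{(n)}\big(z;\,dz,dv^{(1)},\dots,dv^{(r)}\big).$$
This expression is invariant under $\Lambda^r$ and satisfies (5). Since $d(\gamma\langle z\rangle)\equiv\nu^{-1}\gamma\,dz$ modulo $\gamma z$, Lemma 1 gives $\gamma^*\Omega_\phi=\Omega_{\phi'}$. Hence the form descends.

For regularity, take a smooth projective toroidal compactification of $X$ [Pi, La]. If $\Gamma$ is not a congruence group, normalize the compactification for a congruence overgroup and refine the fan. All rational isotropic lines are conjugate under $G(\mathbb Q)$. By the transformation law, it suffices to treat the cusp $K\mathbf e_1$, for arbitrary $\phi$ and an arbitrary lattice.

At this cusp, the torus part of the boundary charts is the quotient of the coordinates $\tau,u_1^{(j)},u_3^{(j)}$ by a lattice of translations
$$\tau\mapsto\tau+b,\qquad(u_1^{(j)},u_3^{(j)})\mapsto(u_1^{(j)}+y_j,\ u_3^{(j)}+\bar y_j).$$
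The charts are open subsets of a torus embedding times $\mathbb C^{r+1}$, where the second factor has coordinates $w,u_2^{(j)}$. The forms $d\tau$ and $du_1^{(j)}$ have logarithmic poles. Every ray of the fan has positive $\tau$-component, so the cusp parameter $q=e(\tau/M)$ vanishes on every boundary divisor.

The coefficients of $\Omega_\phi$ are
$$\sum_x(2\pi ix)^p\,g_{\phi,x}^{(n-p)}(\bar xw)\,e(x\bar x\tau),$$
where $p$ is the number of indices equal to 1. They are holomorphic in $(q,w)$. The terms with $x\ne0$ sum to $q$ times a logarithmic form, which has no pole. The term $x=0$ occurs only for $p=0$. It is a constant multiple of $dw\wedge du_2^{(1)}\wedge\dots\wedge du_2^{(r)}$, which has no pole either. ∎

## 4. Proof of Theorem A

### 4.1. Two kinds of restriction

For $v\in\Lambda$ with $h(v,v)>0$, let $D_v=\{z\in D:z\perp v\}$. Let $C_v$ be its quotient by the stabilizer of $v$ in $\Gamma$. Define
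$$I_v:C_v\times A^r\to X,\qquad(z,t_1,\dots,t_r)\mapsto(z,t_1v,\dots,t_rv).$$

Next, for $\Gamma'\subset SL_2(\mathbb Z)$ neat of finite index, let $\mathcal E^r_{\Gamma'}$ be the open Kuga variety, with coordinates $(\tau,\zeta_1,\dots,\zeta_r)$. A cusp form $F$ of weight $k$ gives the regular form
$$\omega_F=F(\tau)\,d\tau\wedge d\zeta_1\wedge\dots\wedge d\zeta_r.$$
Given $a\in\mathbb Q_{>0}$, choose a positive integer $b$ with $b/a\in\mathbb Z$. For small $\Gamma'$, the formulas
$$z=(a\tau,0,1),\qquad(u_1^{(j)},u_2^{(j)},u_3^{(j)})=(b\zeta_j,0,b\zeta_j)$$
define a map $S_a:\mathcal E^r_{\Gamma'}\to X$. Both $I_v$ and $S_a$ come from homomorphisms of PEL families, so they are algebraic and defined over $\overline{\mathbb Q}$.

Let $\phi=\phi_1\otimes\mathbf 1_{\mathbb Z}$ with $\phi_1\in\mathcal S(K)$. Along $S_a$ we have $w=u_2=0$. Hence
$$S_a^*\Omega_\phi=ab^r(2\pi i)^n\Big(\sum_{m\in\mathbb Z}e^{-\pi\eta m^2}\Big)\,\omega_F,\qquad F(\tau)=\theta_{n,\phi_1}(a\tau).\tag{6}$$
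The constant is nonzero.

Now let $\phi$ be arbitrary, and let $v=b'\gamma\mathbf e_2\in\Lambda$ with $b'\in\mathbb Q^\times$ and $\gamma\in G(\mathbb Q)$. Parametrize $D_v$ by $\gamma\langle(\tau,0,1)\rangle$. After pulling back by $\gamma$ we have $w=u_1=0$ and $u_2^{(j)}=b't_j$. Hence
$$I_v^*\Omega_\phi=2\pi i\,(b')^r\,\theta_{1,\phi''}(\tau)\,d\tau\wedge dt_1\wedge\dots\wedge dt_r,\tag{7}$$
where $\phi''(x)=g^{(r)}_{\phi',x}(0)$ defines an element of $\mathcal S(K)$.

### 4.2. Detection

**Lemma 3.** *Let $\alpha$ be a holomorphic $n$-form on $X$ satisfying (5). If $I_v^*\alpha=0$ for every $v\in\Lambda\cap\mathbb Q^\times G(\mathbb Q)\mathbf e_2$, then $\alpha=0$.*

*Proof.* Pull $\alpha$ back to $D\times V_{\mathbb R}^r$, and expand it using real linear coordinates on $V_{\mathbb R}^r$. Let $c$ be the coefficient of a monomial of degree $d$ in the differentials of the $j$-th factor. It is periodic in $v^{(j)}$, and (5) gives $2^dc(2v^{(j)})=2c(v^{(j)})$. Taking suprema shows that $c=0$ unless $d=1$. When $d=1$, we have $c(v^{(j)})=c(2^{-m}v^{(j)})$ for all $m$, so $c$ is independent of $v^{(j)}$. Thus
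$$\alpha=B_z(dz;dv^{(1)},\dots,dv^{(r)})$$
for a multilinear form $B_z$ depending continuously on $z$.

The sections $v=\text{constant}$ are holomorphic, so $B_z$ is complex linear in its first argument and $J_z$-linear in the others. By (5), it is also symmetric in the last $r$ arguments, and linear in them for the standard complex structure. Since $J_z=-i$ on $\mathbb Cz$, these arguments factor through $V_{\mathbb R}/\mathbb Cz$. Identify this quotient, and the tangent space $T_zD$, with $z^\perp$.

The group $G(\mathbb Q)$ is dense in $G(\mathbb R)$, which is transitive on positive lines. By continuity, the hypothesis gives $B_z(v';v,\dots,v)=0$ for every $z$ and every orthogonal basis $v,v'$ of $z^\perp$. Choose an orthonormal basis $\varepsilon_1,\varepsilon_2$, and take $v=\varepsilon_1+t\varepsilon_2$ and $v'=\varepsilon_2-\bar t\varepsilon_1$. Then
$$B_z(\varepsilon_2;v,\dots,v)=\bar t\,B_z(\varepsilon_1;v,\dots,v)\qquad(t\in\mathbb C).$$
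Both values of $B_z$ are polynomials in $t$, so both vanish identically. By symmetry, $B_z=0$. ∎

**Proposition 4.** *Every $\Omega_\phi$ is of type $K$.*

*Proof.* Put $\alpha=\Omega_\phi-\epsilon\Omega_\phi$. By (F1), it satisfies (5). For $v$ as in Lemma 3, the form $I_v^*\Omega_\phi$ is of type $K$ by (7), (1) and (F2). So $I_v^*\alpha=0$ by (F1), and Lemma 3 gives $\alpha=0$. ∎

### 4.3. Conclusion

By Proposition 4, (6), (T1) and (F2), the form $\omega_F$ is of type $K$ whenever $F$ is a linear combination of functions $f(a\tau)$ with $f$ a newform of weight $k$ with CM by $K$.

The space $M(f)_{\mathbb C}$ is spanned by the forms attached to the Galois conjugates of $f$, together with their complex conjugates. So $\epsilon$ is the identity on $M(f)$. This proves the first assertion of Theorem A. For the same reason, $M_K$ is a sum of copies of $T_n$.

By the theory of complex multiplication, the commutant of any sufficiently small open Galois subgroup on $T_{n,\ell}$ is $K\otimes\mathbb Q_\ell$. Suppose $M,M'$ are motives over a number field $F$ that become sums of copies of $T_n$ over $\overline{\mathbb Q}$. Taking Galois invariants gives
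$$\mathrm{Hom}_F(M,M')\otimes\mathbb Q_\ell=\mathrm{Hom}_{G_F}(M_\ell,M'_\ell).$$

This applies to $M(f)\otimes_LL_\psi$ and, by its construction, to $\operatorname{Res}_{K/\mathbb Q}M(\psi)$. Their $\ell$-adic realizations are isomorphic, compatibly with $L_\psi$. Invertibility is a Zariski-open condition on the $\mathbb Q$-space of $L_\psi$-linear morphisms. It holds at a $\mathbb Q_\ell$-point, hence at a rational point. ∎

## 5. Proof of Theorem B

### 5.1. Extension classes modulo algebraic points

Fix $\ell$. Let $\mathcal R$ be the category of mixed $\mathbb Q$-Hodge structures $M$ equipped with a continuous action of an open subgroup of $G_{\mathbb Q}$ on $M\otimes\mathbb Q_\ell$. Morphisms are Hodge morphisms that are equivariant for some open subgroup. This is a rigid abelian tensor category. Motives and the relative cohomology of morphisms of varieties define objects of $\mathcal R$.

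For an abelian variety $B$, realization of the 1-motives $[\mathbb Z\to B]$ gives a homomorphism
$$\kappa:B(\overline{\mathbb Q})\otimes\mathbb Q\to\mathrm{Ext}^1_{\mathcal R}(\mathbb Q,H_1(B)),$$
functorial in $B$ [De, III, §10]. Its Hodge component is the inclusion into $B(\mathbb C)\otimes\mathbb Q$, and its Galois component is the Kummer map. Define the $K$-vector space
$$\mathcal Q=\mathrm{Ext}^1_{\mathcal R}(\mathbb Q,H_1(A))\big/\kappa\big(A(\overline{\mathbb Q})\otimes\mathbb Q\big).$$

Since $T_n=T_r\otimes_KT_1$, the $K$-linear part of $\underline{\mathrm{Hom}}(T_n,T_r)$ is $H_1(A)$. Write $\varphi\mapsto\varphi^+$ for the projection onto it. Write $\mathrm{pr}:H^r(A^r)\to T_r$ for the natural projection.

A morphism $Z\to Y$ gives an exact sequence
$$0\to H^r(Z)/H^r(Y)\to H^n(Y,Z)\to\ker\big(H^n(Y)\to H^n(Z)\big)\to0.\tag{8}$$
Suppose that $\mu:T_n\to H^n(Y)$ restricts to zero on $Z$, and that $\lambda:H^r(Z)\to T_r$ kills the image of $H^r(Y)$. Pull (8) back by $\mu$ and push it out by $\lambda$. This gives a class in
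$$\mathrm{Ext}^1_{\mathcal R}(T_n,T_r)=\mathrm{Ext}^1_{\mathcal R}(\mathbb Q,\underline{\mathrm{Hom}}(T_n,T_r)).$$
Apply $(\cdot)^+$, and let $\langle\mu,\lambda\rangle\in\mathcal Q$ be the image.

This pairing is $K$-bilinear. For a morphism of pairs $\pi:(Y',Z')\to(Y,Z)$, naturality of (8) gives
$$\langle\pi^*\mu,\lambda'\rangle=\langle\mu,\lambda'\circ\pi^*\rangle.\tag{9}$$

For fibres, the condition on $\lambda$ is automatic.

**Lemma 5.** *Let $Y$ be $X$ or $\mathcal E^r_{\Gamma'}$, and let $Z$ be a fibre. Every Hodge morphism $H^r(Z)\to T_r$ kills the image of $H^r(Y)$.*

*Proof.* The image is a Hodge substructure consisting of monodromy invariants. It suffices to show that an invariant class $\beta$ of type $(r,0)$ is zero.

For $Y=X$, regard $\beta$ as an alternating form on $V_{\mathbb R}^r$. By Borel density it is $G(\mathbb R)$-invariant, hence $J_z$-linear for every $z$. So it kills the images of all the operators $J_z-J_{z'}$. These images span $V_{\mathbb R}^r$, because $V_{\mathbb R}$ is an irreducible real representation of $G(\mathbb R)$. For $\mathcal E^r_{\Gamma'}$, argue in the same way with $SL_2(\mathbb R)$ and $\mathbb R^2$. ∎

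### 5.2. A rigidity lemma

Let $V^+=\{v\in V:h(v,v)>0\}$. Polynomials below are polynomials in $K$-linear coordinates.

**Lemma 6.** *Let $c:V^+\to\mathcal Q$ be $\Gamma$-invariant. Suppose that on every positive definite $K$-plane, $c$ is a homogeneous polynomial of degree $r\ge1$. Then $c=0$.*

*Proof.* After composing with a linear functional, we may assume that $c$ takes values in $K$.

Let $v_*\in V_{\mathbb R}$ be positive. Choose a $K$-basis $v_0,a,b$ of $V$ such that $v_*$ is proportional to some $v_0+s_*a+t_*b$, and such that the complex planes spanned by $v_*,a$ and by $v_*,b$ are positive definite. To find one, start from $v_*$ and two independent positive vectors in $v_*^\perp$, and perturb them to rational vectors.

For $(s,t)\in K^2$ in a small polydisc about $(s_*,t_*)$, the function $c(v_0+sa+tb)$ is a polynomial of degree at most $r$ in each variable separately. By Lagrange interpolation, it is a polynomial in $(s,t)$. By homogeneity, $c$ agrees on the cone over this polydisc with a rational function $R$ that is homogeneous of degree $r$ and regular there.

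The positive lines form a connected set, and the $K$-points of any nonempty open subset are Zariski dense. So $R$ does not depend on $v_*$. It is $\Gamma$-invariant, hence $SL_3(\mathbb C)$-invariant by Borel density, hence constant. Since $r\ge1$, it is zero. ∎

### 5.3. Vanishing at CM points

Call $\mu\in\mathcal H(X)$ *admissible* if $[a]_j^*\mu=\mu\circ a$ for all $a\in\mathcal O$ and all $j$. Such a $\mu$ restricts to zero on every fibre $X_z=\mathcal A_z^r$. Indeed, multiplication by 2 acts by $2^r$ on the image of $\mu$, and by $2^n$ on $H^n(X_z)$.

Let $z\in D\cap V$. This is a CM point, so it is defined over $\overline{\mathbb Q}$. For $\rho_1,\dots,\rho_r\in\mathrm{Hom}(A,\mathcal A_z)\otimes\mathbb Q$, put
$$\lambda(\rho_1,\dots,\rho_r)=\mathrm{pr}\circ(\rho_1\times\dots\times\rho_r)^*:H^r(X_z)\to T_r.$$
The map $\mathrm{pr}$ factors through $H^1(A)^{\otimes r}$. So this expression is $K$-multilinear, where $K$ acts on the $\rho_j$ by precomposition.

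**Proposition 7.** *For admissible $\mu$, any $z\in D\cap V$ and any homomorphism $\rho:A\to\mathcal A_z$,*
$$\langle\mu,\lambda(\rho,\dots,\rho)\rangle=0.$$

*Proof.* For $v\in V\cap z^\perp$, let $\rho_v(t)=tv$, and put
$$c_z(v)=\langle\mu,\lambda(\rho_v,\dots,\rho_v)\rangle.$$
This is a homogeneous polynomial of degree $r$ in $v$.

*Step 1: $c_z(v)$ does not depend on $z$.* We may assume $0\ne v\in\Lambda$. Let $z,z'\in D_v\cap V$. Apply (9) to
$$I_v:(C_v\times A^r,\ A^r\sqcup A^r)\to(X,\ X_z\sqcup X_{z'}),$$
where the two copies of $A^r$ lie over $z$ and $z'$. This gives
$$c_z(v)-c_{z'}(v)=\langle I_v^*\mu,(\mathrm{pr},-\mathrm{pr})\rangle.$$

The image of $I_v^*\mu$ is pure of weight $n$ and lies in the $2^r$-eigenspace of multiplication by 2. So it lies in $H^1(\overline C_v)\otimes H^r(A^r)$, where $\overline C_v$ is the smooth completion. By (9) we may replace $C_v$ by $\overline C_v$. The relevant Künneth summand of (8) is then $H^r(A^r)$ tensored with
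$$0\to\mathbb Q\to H^1(\overline C_v,\{z,z'\})\to H^1(\overline C_v)\to0.$$
Up to sign, the class of this extension is $\kappa(z-z')$ for the Jacobian $\mathrm{Jac}(\overline C_v)$.

The pairing is therefore represented by the image of $\pm\kappa(z-z')$ under the morphism
$$H_1(\mathrm{Jac}(\overline C_v))\to H_1(A),\qquad\xi\mapsto\big(\mathrm{pr}\circ(\xi\otimes1)\circ I_v^*\mu\big)^+.$$
This Hodge morphism is a rational multiple of one induced by a homomorphism of abelian varieties, and every such homomorphism is defined over $\overline{\mathbb Q}$. So the image is $\kappa$ of an algebraic point, and it vanishes in $\mathcal Q$.

*Step 2: $c_z(v)=0$.* Every $v\in V^+$ is orthogonal to some $z\in D\cap V$. So Step 1 defines a function $c$ on $V^+$. It is $\Gamma$-invariant, because $(z,v)$ and $(\gamma\langle z\rangle,\gamma v)$ define the same map to $X$. Every positive definite $K$-plane has the form $V\cap z^\perp$ with $z\in D\cap V$. Lemma 6 now gives $c=0$.

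*Step 3: general $\rho$.* Decompose $\rho=\rho_++\rho_-$ into its $K$-linear and $K$-antilinear parts. Since $\rho_+$ is holomorphic, it equals $\rho_v$ for some $v\in V\cap z^\perp$.

Expand $\lambda(\rho,\dots,\rho)$ by multilinearity. The term involving only $\rho_+$ pairs to zero with $\mu$ by Step 2. If a term $\lambda$ has $\rho_-$ in position $j$, then $\lambda\circ[a]_j^*=\bar a\lambda$. Admissibility and (9) give
$$a\langle\mu,\lambda\rangle=\langle[a]_j^*\mu,\lambda\rangle=\langle\mu,\lambda\circ[a]_j^*\rangle=\bar a\langle\mu,\lambda\rangle.$$
Taking $a\ne\bar a$ shows that $\langle\mu,\lambda\rangle=0$. ∎

### 5.4. Return to the Kuga–Sato variety

**Proposition 8.** *Let $\mu_0\in\mathrm{Hom}(T_n,M_K)$. Let $Z=\mathcal E_y^r\subset W$ be a fibre with $\mathcal E_y$ isogenous to $A$. Then $\langle\mu_0,\lambda\rangle=0$ for every Hodge morphism $\lambda:H^r(Z)\to T_r$.*

*Proof.* Choose an isogeny $\varphi:A\to\mathcal E_y$. As $h^{r,0}(Z)=1$, the map $\lambda$ is a $K$-multiple of $\mathrm{pr}\circ(\varphi^r)^*$, and we may assume they are equal. The pairing is defined, by Lemma 5 and because $Z$ has no $(n,0)$-forms.

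We have $\mu_0(dt^{\otimes n})=\omega_F$, where $F$ is a finite sum of series $\theta_{n,\phi_i}(a_i\tau)$. Choose $\Gamma$ and then $\Gamma'$ small enough, and let $\pi:\mathcal E^r_{\Gamma'}\to W$ be the natural map. By (6),
$$\pi^*\omega_F=\sum_iS_{a_i}^*\Omega_i$$
for suitable theta forms $\Omega_i$ on $X$.

Each $\Omega_i$ is of type $K$ and satisfies (5). Under (F3), it therefore lies in the complex span of the admissible morphisms. Membership in a $K$-subspace can be tested after extending scalars to $\mathbb C$. Hence
$$\pi^*\mu_0=\sum_iS_{a_i}^*\mu_i$$
with each $\mu_i$ admissible.

Lift $y$ to $\tau$ in the upper half-plane. Then $\tau\in K$, so $z_i=(a_i\tau,0,1)$ lies in $D\cap V$. On the fibre over $\tau$, the composite $S_{a_i}\circ\varphi^r$ is the $r$-th power of a homomorphism $\rho_i:A\to\mathcal A_{z_i}$. By (9) and Proposition 7,
$$\langle\mu_0,\lambda\rangle=\langle\pi^*\mu_0,\lambda\rangle=\sum_i\langle\mu_i,\lambda(\rho_i,\dots,\rho_i)\rangle=0.\qquad∎$$

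### 5.5. Conclusion

We first describe $\Phi$. By §4.3, $M_K\cong T_n^m$ for some $m$. Write $H^r(A^r)=T_r\oplus R'$. All Hodge types $(p,q)$ of $R'$ satisfy $|p-q|\le r-2$. So all types of $\underline{\mathrm{Hom}}(T_n,R')$ satisfy $|p-q|\ge3$. The same holds for the antilinear part of $\underline{\mathrm{Hom}}(T_n,T_r)$.

Thus $\Phi$ factors through $H_1(A)^m$. Since the Hodge endomorphisms of $H_1(A)$ are given by $K$, there is $\mu_0\in\mathrm{Hom}(T_n,M_K)$ with
$$\Phi(\varphi)=(\mathrm{pr}\circ\varphi\circ\mu_0)^+\qquad(\varphi\in H_K).$$
In particular, $\Phi$ is motivated.

The complex and $\ell$-adic Abel–Jacobi classes of $\Delta$ are the two components of one class $\mathrm{AJ}(\Delta)\in\mathrm{Ext}^1_{\mathcal R}(\mathbb Q,H)$. This class is obtained by pulling back the homology sequence of $(W\times A^r,|\Delta|)$ along the fundamental class of $\Delta$ [Ja, §9].

Enlarge the support $|\Delta|$ to $Z\times A^r$, and take the Künneth summand containing $H_r(A^r)$. The sequence becomes $\underline{\mathrm{Hom}}(-,H^r(A^r))$ applied to the cohomology sequence of $(W,Z)$. The class of $\Delta$ becomes the correspondence $\Delta_*:H^r(Z)\to H^r(A^r)$. Consequently, the image of $\Phi(\mathrm{AJ}(\Delta))$ in $\mathcal Q$ is
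$$\pm\langle\mu_0,\mathrm{pr}\circ\Delta_*\rangle.$$
This vanishes by Proposition 8, applied to each component of $Z$.

So $\Phi(\mathrm{AJ}(\Delta))=\kappa(P)$ for some $P\in A(\overline{\mathbb Q})\otimes\mathbb Q$. The Hodge component of this equality says that $P=P(\Delta)$, which proves part 1. The Galois component is part 2.

For part 3, part 2 and the equivariance of the $\ell$-adic Abel–Jacobi map show that $P(\sigma\Delta)$ and $\sigma P(\Delta)$ have the same Kummer class over some number field $F'$. The Kummer map is injective on $A(F')\otimes\mathbb Q$ by the Mordell–Weil theorem. So the two points are equal. ∎

## 6. The corollaries

*Proof of Corollary C.* Extend coefficients to $\overline{\mathbb Q}_\ell\cong\mathbb C$. Each modular motive then splits into rank two motives $M_g$, indexed by newforms $g$.

If $g$ has CM, Theorem A (or (T2) in weight 2) places $M_g$ in the tensor category of a CM elliptic curve. If $g$ has no CM, every open Galois subgroup has Zariski-dense image in $GL_2$ [Ri], so $M_g$ is simple. Twisting by a Dirichlet character is a linear combination of the correspondences $\tau\mapsto\tau+b$ with $b\in\mathbb Q$. It therefore does not change $M_g$ over $\overline{\mathbb Q}$. Since $\bar g$ is a twist of $g$, Poincaré duality shows that $\wedge^2M_g$ is a Tate motive.

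It suffices to consider the category generated by $\mathbb Q(1)$, by $\mathfrak h^1(B)$ for a product $B$ of CM elliptic curves, and by $M_{g_1},\dots,M_{g_s}$ for non-CM forms no two of which are twists. Let $\mathcal G$ be its motivic Galois group. Let $\mathcal T$ be the quotient belonging to $\mathfrak h^1(B)\oplus\mathbb Q(1)$. The kernel of $\mathcal G\to\mathcal T$ lies in $SL_2^s$.

Let $\mathcal G_\ell\subset\mathcal G$ be the connected $\ell$-adic monodromy group. It surjects onto $\mathcal T$, by the known Tate conjecture for products of CM elliptic curves. Its derived group lies in $SL_2^s$ and surjects onto each factor.

Suppose the derived group failed to surject onto some pair of factors. By Goursat's lemma, the two three-dimensional adjoint representations would agree on an open subgroup. They would then differ by a finite-order character, which is trivial by self-duality and comparison of determinants. The forms would have equal weights and isomorphic projective representations, so they would be twists of each other. This is excluded.

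A semisimple subgroup of $SL_2^s$ that surjects onto each factor and each pair of factors is the whole group. Thus $\mathcal G_\ell=\mathcal G$, and the two groups have the same invariants. ∎

*Proof of Corollary D.* Weissauer proved that every holomorphic 2-form on a Siegel modular threefold is a sum of theta series of positive definite binary quadratic spaces ([We]; see also [HH, Thm. 4.2]). These 2-forms are regular by [FP].

For a fixed space $(K,\,a\,x\bar x)$, the theta 2-forms span an $Sp_4(\mathbb Q)$-stable space. Their restrictions to the diagonal $\mathbb H\times\mathbb H$ have the form
$$\sum_{x_1,x_2\in K}\phi(x_1,x_2)\,x_1x_2\,e(ax_1\bar x_1\tau_1+ax_2\bar x_2\tau_2)\,d\tau_1\wedge d\tau_2.$$
By (T1) and (T2), these restrictions are of type $K$, with $n=2$.

For such a theta form $\alpha$, the form $\alpha-\epsilon\alpha$ therefore vanishes on every rational translate of the diagonal. By density, it vanishes on every real translate. The second exterior power of the tangent space is irreducible under $U(2)$, so $\alpha=\epsilon\alpha$.

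Thus the complement in $\mathfrak h^2(S)$ of the $T_2(K)$-isotypic parts, as $K$ varies, has no $(2,0)$-part. It is spanned by divisor classes, by the Lefschetz $(1,1)$ theorem. By Theorem A, each $T_2(K)$ is a summand of the motive of any weight 3 newform with CM by $K$. ∎
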